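\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[Thompson's conjecture]{Thompson's conjecture on squares of\\conjugacy classes in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thompson's conjecture, unitriangular factorization, companion matrix}
\subjclass[2020]{Primary 20D06; Secondary 20E45, 20G40}
\begin{abstract}
Every finite non-abelian simple group is shown to be the square of one of its conjugacy classes, as conjectured by J.~G.~Thompson.
\end{abstract}
\maketitle

\section{Introduction}
Thompson conjectured that every finite non-abelian simple group $S$ has a conjugacy class $C$ with $C^2=S$. This is stronger than the conjecture of Ore, proved in \cite{LOST}, that all elements of $S$ are commutators. Thompson's conjecture is known for alternating groups \cite{Hsu}, sporadic groups \cite{NPC} and groups of order less than $10^6$ \cite{Karni}. Ellers and Gordeev \cite{EG} proved it for groups of Lie type over fields with more than $8$ elements. Further families were treated in \cite{Gow,Lev,BN,GM}. More recently Larsen and Tiep \cite{LT1,LT2} used character estimates to prove it for all simple groups of sufficiently large order. Here we prove the conjecture in full (Theorem~\ref{thm:main}).

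The method comes from Smolensky's paper on commutator width over rings \cite{Smo}, which develops that of Vaserstein and Wheland \cite{VW}. There a product $uv$ of triangular elements is rewritten as $(u\pi)(\pi^{-1}v)$ with $\pi$ a Coxeter element, so that both factors are governed by companion matrices, and matrix blocks with no fixed vectors on a unipotent radical take the place of torus elements. Neither device needs a supply of units, which is what small fields lack. We use them to prescribe the characteristic polynomials of two factors inside a Levi subgroup of type $\mathsf A$.

The passage from a Levi subgroup to the whole group (Lemma~\ref{lemma:radical}) is due to Ellers and Gordeev. They combined it with a theorem of Lev \cite{Lev} that needs all eigenvalues to lie in the ground field. Our replacements for that theorem are Lemmas~\ref{lemma:nonprimary}, \ref{lemma:corner} and~\ref{lemma:prime}; the closest earlier statement is the decomposition theorem of B\"unger and Nielsen \cite{BN}. No machine calculations are made. The groups ${}^3\mathsf D_4(2)$ and ${}^2\mathsf F_4(2)'$ are handled with a few entries of \cite{Atlas}, and for $PSU_3(3)$ we quote \cite{Karni}.

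Below $G=\mathbf G^F$ is a finite quasisimple group of Lie type over $\F_q$, possibly twisted, with $\mathbf G$ simple and simply connected. Its Weyl group $W$ and its roots are those of $\mathbf G$, and the nodes of the Dynkin diagram carry Bourbaki's labels. Let $H$ and $U^\pm$ be the standard torus and the unitriangular subgroups of $G$. An $F$-stable set of nodes $J$ defines two opposite parabolic subgroups, with Levi subgroup $L_J$ and unipotent radicals $Q_J^\pm$. Put $U_J^\pm=U^\pm\cap L_J$ and $E_J=\langle U_J^+,U_J^-\rangle$.

We need the following case of the Gauss decomposition with prescribed semisimple part, valid for all such $G$ \cite{EGGauss}:
\begin{equation}\label{eq:gauss}
\text{every non-central $g\in G$ is conjugate to an element of $U^-U^+$.}
\end{equation}

Centralizers of semisimple elements of $\mathbf G$ are connected \cite{St}. Hence semisimple elements of $G$ that are conjugate in $\mathbf G$ are conjugate in $G$. In particular, they are all \emph{real}, i.e.\ conjugate to their inverses, when $-1\in W$. A semisimple element is \emph{regular} if no root takes the value $1$ on it. It then centralizes no non-trivial unipotent element.

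\section{Companion matrices and characteristic polynomials}
In this section $K$ is a finite field, and polynomials are monic with non-zero constant term. We write $\chi_X$ for the characteristic polynomial of $X$. The polynomials $f^*$ and $f_{[c]}$ are obtained from $f$ by inverting its roots and by multiplying them by $c\in K^*$, respectively.

\begin{definition}
A matrix $A\in GL_n(K)$ \emph{links} $f$ to $h$ if there is $X\in GL_n(K)$ with $\chi_X=f$ and $\chi_{AX}=h$. It is \emph{primary} if $\chi_A$ is a power of an irreducible polynomial.
\end{definition}
Both properties depend only on the similarity class of $A$.

Call $Y=(y_{ij})$ a \emph{Hessenberg matrix} if $y_{ij}=0$ for $i>j+1$ and all $y_{j+1,j}$ are non-zero. An example is the lift $\pi$ of a Coxeter element given by
\[ \pi e_i=e_{i+1}\ (i<n),\qquad \pi e_n=\delta e_1,\qquad \delta\in K^*. \]
For $0<s<n$ let $Q_s$ be the group of matrices $\left(\begin{smallmatrix}1_s&B\\0&1_{n-s}\end{smallmatrix}\right)$.

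\begin{lemma}\label{lemma:hessenberg}
Let $Y\in GL_n(K)$ be a Hessenberg matrix. As $\tau$ runs over $Q_s$, the polynomial $\chi_{\tau Y}$ takes every value of degree $n$ with constant term $\chi_Y(0)$.
\end{lemma}
\begin{proof}
Give the position $(i,j)$ the level $j-i+1$. The coefficient of $t^{n-k}$ in $\chi_Y$ is a linear form in the entries of level $k$ plus a polynomial in the entries of lower levels. The coefficients of this form are, up to sign, products of subdiagonal entries, so they are non-zero.

For $1\leqslant k<n$ choose $i\leqslant s<j\leqslant n$ with $j-i=k$. Adding $c$ times row $j$ to row $i$ keeps the entries of levels below $k$ and changes exactly one entry of level $k$, by $cy_{j,j-1}$. So the coefficients can be adjusted in the order $k=1,\ldots,n-1$.
\end{proof}

\begin{lemma}\label{lemma:nonprimary}
Let $A\in GL_n(K)$ be non-primary, and let $f,h$ have degree $n$ and satisfy $h(0)=f(0)\det A$. Then $A$ links $f$ to $h$.
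\end{lemma}
\begin{proof}
We may take $A=\diag(A_1,A_2)$, with $\chi_{A_1}$ and $\chi_{A_2}$ coprime and $A_1$ of size $s$. Every invertible matrix is similar to a product of a lower and an upper triangular one \cite{Sou}. So we may also assume $A=vu$, where $v$ is lower triangular, $u$ is upper triangular, and both are block diagonal.

The matrix $u^{-1}\pi$ is Hessenberg. By Lemma~\ref{lemma:hessenberg} we can choose $\delta$ and $\tau\in Q_s$ so that $X=\tau u^{-1}\pi$ has $\chi_X=f$.

Now reorder the basis as $e_s,\ldots,e_1,e_n,\ldots,e_{s+1}$. This preserves $Q_s$ and makes $v$ upper triangular. It also makes $\pi^{-1}$ Hessenberg, since $\pi^{-1}$ sends each basis vector to a multiple of the cyclically next one. So $(v\pi)^{-1}$ is Hessenberg in the new basis, and there is $\tau_1\in Q_s$ for which $\tau_1^{-1}(v\pi)^{-1}$ has characteristic polynomial $h^*$. Then $\tau_1v\pi=(\tau_1A\tau^{-1})X$ has characteristic polynomial $h$. The matrix $\tau_1A\tau^{-1}$ is block triangular with diagonal blocks $A_1,A_2$, and is therefore similar to $A$.
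\end{proof}

\begin{lemma}\label{lemma:special}
Let $A\in GL_n(K)$, and let $f,h$ have degree $n$ and satisfy $h(0)=f(0)\det A$. Then $A$ links $f$ to $h$ in each of the following cases:
\begin{itemize}
\item[(a)] $A$ is $c$ times a transvection, and $h\neq f_{[c]}$;
\item[(b)] $n=2$ and $\chi_A$ is irreducible;
\item[(c)] $h=f$, $(A-1)^2=0$ and $\rk(A-1)\neq1$;
\item[(d)] $h=f$ and $A$ is unipotent of Jordan type $(3,1,\ldots,1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) This is Levelt's construction of hypergeometric groups. The companion matrices $Z_1$ of $h$ and $Z_2$ of $f_{[c]}$ differ in one column and have equal determinants. Hence $Z_1Z_2^{-1}$ is a transvection, and we take $X=c^{-1}Z_2$.

(b) Identify $K^2$ with the field $K[A]$, and let $\sigma$ be its Galois involution over $K$. Every matrix has the form $X=\xi+\eta\sigma$ with $\xi,\eta\in K[A]$. The traces of $X$ and $AX$ are the field traces of $\xi$ and $A\xi$, and the choice of $\xi$ prescribes both. The norm $N$ is surjective, so the choice of $\eta$ then prescribes $\det X=N(\xi)-N(\eta)$.

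(c) We may assume $s=\rk(A-1)\geqslant2$; note that $2s\leqslant n$. For $\tau=(b_{ij})\in Q_s$ one has
\[ \chi_{\tau\pi}=t^n-\sum_{i\leqslant s<j}b_{ij}t^{n-(j-i)}-\delta . \]
Choose $X=\tau\pi$ with $\chi_X=f$. It is enough to find an $s\times(n-s)$ block $B$ of rank $s$ with zero sum along every diagonal: the corresponding element of $Q_s$ is similar to $A$, and multiplication by it does not change $\chi_X$. Such a $B$ is obtained by padding with zero columns a direct sum of copies of the invertible matrices
\[ \begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\begin{pmatrix}-1&1&0\\1&1&-1\\0&-1&0\end{pmatrix}. \]

(d) Let $X$ be the companion matrix of $f$ and $w$ a cyclic vector. As $n\geqslant3$, there is a row $\varphi$ with $\varphi X^{-1}w=\varphi w=0$ and $\varphi Xw=1$. Put $\tau=1+w\varphi$ and $A'=\tau X\tau^{-1}X^{-1}$. Then $A'$ links $f$ to $f$. The matrix
\[ A'-1=w(\varphi-\varphi X^{-1})-Xw\varphi X^{-1} \]
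has rank $2$ and acts on its image by $Xw\mapsto w\mapsto0$. So $A'$ is similar to $A$.
\end{proof}

The next lemma shows that one extra dimension is enough to get around all other primary matrices.

\begin{lemma}\label{lemma:corner}
Let $n\geqslant2$, let $M\in SL_{n+1}(K)$ be non-scalar or the identity, and let $f$ have degree $n$. Then $M$ is conjugate in $SL_{n+1}(K)$ to a matrix whose upper left $n\times n$ corner $A$ has determinant $1$ and links $f$ to $f$. If $|K|=2$, $n\geqslant3$ and $M^2\neq1$, then $A$ can be taken non-primary.
\end{lemma}
\begin{proof}
Conjugation by $\diag(1,\ldots,1,d)$ keeps the corner, so we may conjugate in $GL_{n+1}(K)$. Assume $M\neq1$ and write $M=\diag(D,Z)$, where $Z$ is the companion matrix of the minimal polynomial $\mu$ of $M$, of degree $k\geqslant2$. Let $p$ be any polynomial of degree $k-1$. In the basis $1,t,\ldots,t^{k-2},p$ of $K[t]/(\mu)$ the corner of $Z$ is the companion matrix $Z_p$ of $p$. So we can reach $A=\diag(D,Z_p)$. The condition $\det A=1$ fixes $p(0)$ and leaves $|K|^{k-2}$ choices for $p$.

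Let $k\geqslant3$. If $D$ is non-empty, at most one choice makes $A$ primary. If $D$ is empty and $n\geqslant3$, choose $p\neq(t-1)^n$ with $p(1)=0$. In both cases we get a non-primary $A$, and Lemma~\ref{lemma:nonprimary} applies. If $D$ is empty and $n=2$, choose $p$ irreducible and use Lemma~\ref{lemma:special}(b).

Let $k=2$, so that $p=t-c$. We may assume that $A$ is primary. Then $c$ is an eigenvalue of $D$, hence a root of $\mu$. Since $\det Z=(\det D)^{-1}=c$, we get $\mu=(t-c)(t-1)$.

Suppose $c\neq1$. Then $A=c\cdot1_n$, and this corner will do if $f_{[c]}=f$. Otherwise note that $M$ is similar to
\[ c+(e_1+e_{n+1})\bigl(e_2+(1-c)e_{n+1}\bigr)^{\mathsf T}. \]
The corner of this matrix is $c$ times a transvection, and Lemma~\ref{lemma:special}(a) applies.

Suppose $c=1$. Then $(M-1)^2=0$, $(A-1)^2=0$ and $\rk(A-1)=\rk(M-1)-1$. So Lemma~\ref{lemma:special}(c) applies unless $\rk(M-1)=2$. In that case $M$ is similar to $\diag(1_{n-3},1_4+N)$, where
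\[ Ne_1=0,\quad Ne_2=e_1,\quad Ne_3=e_2+e_4,\quad Ne_4=-e_1, \]
and Lemma~\ref{lemma:special}(d) applies to the corner of this matrix.

For $|K|=2$ and $n\geqslant3$, a primary corner was used only when $M^2=1$.
\end{proof}

When there is no extra dimension, we allow two targets instead.

\begin{lemma}\label{lemma:prime}
Let $n$ be a prime, and let $f\neq h$ be irreducible of degree $n$ with $f(0)=h(0)$. If $A\in SL_n(K)$ is non-scalar or the identity, then it links $f$ to $f$ or to $h$.
\end{lemma}
\begin{proof}
Put $r=|K|$. By Lemmas~\ref{lemma:nonprimary} and \ref{lemma:special}(a),(b) we may assume that $n$ is odd, and that either $\chi_A$ is irreducible, or $A=cu$ with $u$ unipotent and $e=\dim\ker(u-1)\leqslant n-2$. We show that $A$ then links $f$ to $f$.

Let $(n,r)=(3,2)$. A unipotent $A$ is covered by Lemma~\ref{lemma:special}(d). If $\chi_A$ is irreducible, it equals $f$ or $f^*$, and $A^2$ is similar to $A$. So $X=A$ or $X=A^{-2}$ will do.

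Let $(n,r)\neq(3,2)$ and $\chi_x=f$. By the Frobenius formula it suffices to show that
\[ \Sigma=\sum_\psi|\psi(x)|^2\,\psi(A)/\psi(1) \]
is positive, where $\psi$ runs over the irreducible characters of $GL_n(K)$. Since $n$ is an odd prime, those not vanishing at $x$ are of two kinds \cite{Green}, \cite[Ch.~III, IV]{Mac}.
\begin{itemize}
\item The unipotent characters $\psi_0=1,\psi_1,\ldots,\psi_{n-1}$ labelled by hooks, each with $r-1$ twists by characters of the determinant. Their degrees increase, and $\psi_1(1)=r+\dots+r^{n-1}$. They are non-negative on unipotent elements, and $\psi_k(y)=(-1)^k$ if $\chi_y$ is irreducible.
\item Cuspidal characters $\psi_\theta$, of degree $d=\prod_{i=1}^{n-1}(r^i-1)$. They are labelled by Galois orbits of characters $\theta$ of $\F_{r^n}^*$ that do not factor through the norm. If $\chi_y$ is irreducible with a root $\eta$, then $\psi_\theta(y)=\sum_{i=0}^{n-1}\theta(\eta^{r^i})$. Moreover $|\psi_\theta(cu)|=\prod_{i=1}^{e-1}(r^i-1)$.
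\end{itemize}
Since $\sum_\psi|\psi(x)|^2=r^n-1$, for $A=cu$ we obtain
\[ \Sigma\geqslant r-1-\frac{r^n-1}{(r^{n-1}-1)(r^{n-2}-1)}>0. \]
Let $\chi_A$ be irreducible. Use the formula for $\psi_\theta(y)$ to define $|\psi_\theta(x)|^2\psi_\theta(A)$ for all $\theta$. The sum of these numbers is non-negative by orthogonality, and each of the $r-1$ excluded characters $\theta$ contributes $n^3$ to it. Thus
\[ \Sigma\geqslant(r-1)\Bigl(1-\frac1{\psi_1(1)}-\frac{n^2}{d}\Bigr)\geqslant(r-1)\Bigl(1-\frac1{12}-\frac9{16}\Bigr)>0.\qedhere \]
\end{proof}

\section{Proof of the main result}
\begin{lemma}\label{lemma:radical}
Let $C$ be a conjugacy class of $G$, and suppose that $l_1,l_2\in C\cap L_J$ centralize no non-trivial element of $Q_J^\pm$. Then $Q_J^-\,l_1l_2^{-1}\,Q_J^+\subseteq CC^{-1}$.
\end{lemma}
\begin{proof}
The map $w\mapsto wl_iw^{-1}l_i^{-1}$ from $Q_J^\pm$ to itself is injective, hence bijective. So $Q_J^-l_1$ and $Q_J^+l_2$ lie in $C$.
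\end{proof}

\begin{lemma}\label{lemma:levi}
Let $I$, $J$ be $F$-stable sets of nodes, possibly empty. Suppose that $E_I$ is a special linear group and $E_J$ is a product of groups $SL_{k+1}(K)$, $k\geqslant2$. Let $J'\subseteq J$ correspond to the upper left subgroups $SL_k(K)$, and suppose that no node of $I$ lies in $J'$ or is adjacent to it. Let $f$ have degree $k$. Then every non-central $g\in G$ is conjugate to an element of
\[ Q^-_{I\cup J'}\,AB\,Q^+_{I\cup J'}, \]
where each component of $A\in E_{J'}$ links $f$ to $f$, and $B\in E_I$ is non-scalar or the identity.
\end{lemma}
\begin{proof}
A product of a lower and an upper unitriangular matrix is non-scalar or the identity. By \eqref{eq:gauss} we may assume $g\in Q_J^-MQ_J^+$ with $M\in U_J^-U_J^+$. The group $E_J$ normalizes $Q_J^\pm$, so Lemma~\ref{lemma:corner}, applied to each component of $M$, conjugates $g$ into $Q_{J'}^-AQ_{J'}^+$. It remains to note that $Q_{J'}^-=Q_{I\cup J'}^-U_I^-$ and $Q_{J'}^+=U_I^+Q_{I\cup J'}^+$, and that $A$ commutes with $U_I^\pm$.
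\end{proof}

In the symplectic group a good Levi component can be found directly. The argument is related to the study of products of two quadratic unipotent elements in \cite{dSP}.

\begin{lemma}\label{lemma:symplectic}
Let $g\in Sp_{2n}(K)$, $n\geqslant2$. In a suitable symplectic basis the upper left $n\times n$ corner of $g$ or of $-g$ has determinant $1$ and links every polynomial of degree $n$ to itself.
\end{lemma}
\begin{proof}
The underlying space is an orthogonal sum of $g$-invariant subspaces $V$, on each of which $g$ either is cyclic or has exactly two Jordan blocks, of equal size and with the same eigenvalue $\pm1$ \cite{Hup}. We claim that $g|_V$ has corner $1$ in some basis if it is cyclic or unipotent.

Put $N=g-1$ and $R=K[g+g^{-1}]$. The adjoint of $N$ is $N^*=g^{-1}-1$. We have $N^*N\in R$, $N^2\in Rg$ and $K[g]=R+Rg$. Elements of $R$ are self-adjoint, and every subspace $Rw$ is totally isotropic. It suffices to find totally isotropic $L,L'$ with $L+L'=V$ and $NL\subseteq L'$. If $V=K[g]w$, take $L=Rw$ and $L'=NL$.

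Let $N$ be nilpotent with two blocks of size $m$, and choose $w\notin NV$. Put $Z=Rw$ for even $m$ and $Z=RN^*w$ for odd $m$. A non-zero vector of $Z$ is $N^jw$ times a unit of $K[g]$, where $j<m$ and $j\equiv m\pmod2$. So $Z\cap\ker N=0$. The line $(Kw+NV)^\perp$ lies in $\ker N$, hence not in $Z$. Thus there is $w'\in Z^\perp$ outside $Kw+NV$, and $w,w'$ generate $V$ over $K[g]$. The claim follows by taking
\begin{align*}
L&=Rw+Rw', & L'&=NL && \text{for even }m,\\
L&=Rw+RNw', & L'&=RNw+Rgw' && \text{for odd }m.
\end{align*}

Applying the claim to $\pm g$, we split the space as $V_+\perp V_-$ and get the corner $\diag(1_a,-1_b)$, with $b=0$ in characteristic $2$. If $a$ or $b$ is even, then up to sign this corner is the identity or is non-primary of determinant $1$, and Lemma~\ref{lemma:nonprimary} finishes the proof.

Let $a$ and $b$ be odd. For symmetric $T$, conjugation by $\left(\begin{smallmatrix}1&T\\0&1\end{smallmatrix}\right)$ replaces the corner $A$ of $\left(\begin{smallmatrix}A&*\\D&*\end{smallmatrix}\right)$ by $A+TD$. Suppose $g|_{V_+}\neq1$. The block $D$ of $g|_{V_+}$ is symmetric, and it is non-zero after exchanging $L$ and $L'$ if necessary. Choose $z$ with $z^{\mathsf T}Dz\neq0$ and put $T=-2zz^{\mathsf T}/z^{\mathsf T}Dz$. Then $1+TD$ is a reflection, and $(a,b)$ becomes $(a-1,b+1)$. The case $g|_{V_-}\neq-1$ is symmetric.

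It remains to consider $g=1_{2a}\perp-1_{2b}$. Put $P=\diag(1,-1)$ and $D=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The summand $1_2\perp-1_2$ is conjugate to $\diag(P,P)$. Conjugation by the lower unitriangular matrix with block $\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ takes it to $\left(\begin{smallmatrix}P&0\\D&P\end{smallmatrix}\right)$. As $TD$ runs over all matrices of trace zero, we can arrange $P+TD=D$. The corner of $g$ is now $\diag(D,1_{a-1},-1_{b-1})$, and Lemma~\ref{lemma:nonprimary} or Lemma~\ref{lemma:special}(b) applies.
\end{proof}

\begin{theorem}\label{thm:main}
Every finite non-abelian simple group $S$ has a conjugacy class whose square is $S$.
\end{theorem}
\begin{proof}
Alternating groups, sporadic groups and $PSU_3(3)=\mathsf G_2(2)'$ are covered by \cite{Hsu,NPC,Karni}. This includes $Sp_4(2)'=A_6$ and $SL_4(2)=A_8$. We postpone ${}^3\mathsf D_4(2)$ and ${}^2\mathsf F_4(2)'$. By the classification, every other $S$ has the form $G/Z(G)$. We exhibit $l\in G$ with real image in $S$ such that, for its class $C$, the set $CC^{-1}Z(G)$ contains every non-central $g$. The image of $C$ is then the required class.

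Let $x_k\in GL_k(q)$ be a Singer cycle, of order $q^k-1$. If $k\geqslant2$ and $(k,q)\neq(2,2)$, the $2k$ eigenvalues of $x_k$ and $x_k^{-1}$ are distinct and lie outside $\F_q$.

\smallskip
\emph{Rank one.} Let $G$ be $SL_2(q)$, $SU_3(q)$, ${}^2\mathsf B_2(q)$ or ${}^2\mathsf G_2(q)$, with $q\geqslant4$. An element $l\in H$ of order $q-1$ is regular and real. Apply \eqref{eq:gauss} and Lemma~\ref{lemma:radical} with $J=\varnothing$ and $l_1=l_2=l$.

\smallskip
\emph{Linear groups.} Let $G=SL_n(q)$, $n\geqslant3$. Let $p_{2k}$ be the minimal polynomial of an element of order $q^k+1$, and $p_0=1$. Then $\deg p_{2k}=2k$, $p_{2k}^*=p_{2k}$ and $p_{2k}(0)=1$. Define $l$ by its characteristic polynomial:
\begin{itemize}
\item $(t-1)p_{n-1}$ for odd $n$;
\item $(t-a)(t-a^{-1})p_{n-2}$ with $a^2\neq1$, for even $n$ and $q\geqslant4$;
\item $(t^2-1)p$ for $q=3$ and $n\equiv0\pmod4$, and $(t^4-1)p$ for $q=3$ and $n\equiv2\pmod4$. Here $\deg p=2k$ with $k$ odd, and $p$ is the minimal polynomial of an element of order $2(3^k+1)$.
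\end{itemize}
In each case $l$ is regular of determinant $1$. The inverse $l^{-1}$ is conjugate to $l$ in the first two cases and to $-l$ in the third. Moreover $\chi_l=(t-c)f$ for some $c\in\F_q$. Apply Lemma~\ref{lemma:levi} with $E_J=G$ and $I=\varnothing$, and choose $X$ with $\chi_X=\chi_{AX}=f$. Lemma~\ref{lemma:radical} now applies to
\begin{equation}\label{eq:pair}
l_1=\diag(AX,c),\qquad l_2=\diag(X,c).
\end{equation}

For $q=2$ and even $n\geqslant6$ take $\chi_l=p_{n-6}ff^*$, where $f=t^3+t+1$, and let $L_J=GL_{n-3}(2)\times GL_3(2)$. A transvection is conjugate into $Q_J^+$, so Lemma~\ref{lemma:radical} covers it with $l_1=l_2$. The other involutions lie in $CC^{-1}$ by Lemma~\ref{lemma:special}(c). Let $g^2\neq1$. A non-primary matrix over $\F_2$ does not square to $1$, so the last assertion of Lemma~\ref{lemma:corner} can be used three times. It conjugates $g$ into $Q_J^-\diag(A,B)Q_J^+$ with $A$ non-primary. By Lemma~\ref{lemma:prime}, $B$ links $f$ to some $h\in\{f,f^*\}$. By Lemma~\ref{lemma:nonprimary}, $A$ links $\chi_l/f$ to $\chi_l/h$. So Lemma~\ref{lemma:radical} applies.

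\smallskip
\emph{Symplectic groups.} Let $G=Sp_{2n}(q)$, $n\geqslant2$, $(n,q)\neq(2,2)$. The element $l=x_n$ of the Levi subgroup $GL_n(q)$ is regular and real. Apply Lemmas~\ref{lemma:symplectic} and~\ref{lemma:radical}. This also covers $\mathsf B_n(q)$ for even $q$.

\smallskip
\emph{Orthogonal groups.} Write the eigenvalues of a semisimple element on the natural module as $\lambda_i^{\pm1}$, omitting one eigenvalue $1$ in type $\mathsf B$. Regularity means that $\lambda_i\neq\lambda_j^{\pm1}$ for $i\neq j$, and in type $\mathsf B$ also that $\lambda_i\neq1$. Let $J=\{1,\ldots,n-1\}$, so that $E_J=SL_n(q)$, and put $l_0=\diag(x_{n-1},\det x_{n-1}^{-1})\in E_J$.
\begin{itemize}
\item For $\mathsf B_n(q)$, $\mathsf D_{n+1}(q)$, ${}^2\mathsf D_{n+1}(q)$ with $n\geqslant3$, $q\geqslant3$, take $l=l_0$.
\item For $\mathsf D_n(2)$ with $n\geqslant4$, take $l=l_0$.
\item For ${}^2\mathsf D_{n+1}(2)$ with $n\geqslant4$, take $l=l_0z$, where $z$ has order $3$ and generates the factor $\Omega_2^-(2)$ of $L_J$.
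\end{itemize}
These elements are regular. The first is real because some element of $W$ acts as $-1$ on the span of $J$. The other two are real because $q=2$ and one of the $\lambda_i$ equals $1$. Apply Lemmas~\ref{lemma:levi} and~\ref{lemma:radical} with the pair \eqref{eq:pair}, multiplied by $z$ in the last case.

For ${}^2\mathsf D_4(2)$ take $l=x_3\in E_I=SL_3(2)$, where $I=\{1,2\}$. It is again regular and real. Use Lemma~\ref{lemma:levi} with $J=\varnothing$, Lemma~\ref{lemma:prime} with $f=\chi_l$ and $h=f^*$, and Lemma~\ref{lemma:radical}.

\smallskip
\emph{Unitary groups.} Let $G$ be $SU_{2n}(q)$ or $SU_{2n+1}(q)$, $n\geqslant2$, and let $K=\F_{q^2}$. The matrices in $GL_n(K)$ with determinant in $\F_q$ embed in a Levi subgroup. A matrix with eigenvalues $\lambda_i$ then acts on the natural module with eigenvalues $\lambda_i$, $\lambda_i^{-q}$, and also $1$ in odd dimension.

Let $\mu$ have order $q^2+1$, and let $y,y'\in SL_2(K)$ have eigenvalues $\mu^{\pm1}$ and $\mu^{\pm q}$. The polynomials $\chi_y$, $\chi_{y'}$ are distinct and irreducible over $K$. In each row of the following table $l$ and $l'$ have the same eigenvalues on the natural module, and these are distinct and closed under inversion. So $l$ is regular, real and conjugate to $l'$. Here $x\in SL_3(q)$ has order $q^2+q+1$, and $\omega\in\F_4$ has order $3$.
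\[
\begin{array}{l|l|l}
 & l & l'\\\hline
n=2 & y & y'\\
n=3 & x & x^{-1}\\
n\geqslant4,\ (n,q)\neq(4,2) & \diag(x_{n-2},y) & \diag(x_{n-2},y')\\
(n,q)=(4,2) & \diag(\omega y,\omega^2y) & \diag(\omega y,\omega^2y')
\end{array}
\]
Apply Lemma~\ref{lemma:levi}, with $E_I$ the special linear group of the last block. For $n\leqslant3$ put $J=\varnothing$. For $n\geqslant4$ let $E_J$ be the upper left $SL_{n-1}(K)$, and let $f$ be the characteristic polynomial of the first block. By Lemma~\ref{lemma:prime}, $B$ links the characteristic polynomial of the last block of $l$ to that of $l$ or of $l'$. Thus $AB=l_1l_2^{-1}$ with block diagonal $l_1,l_2\in C$, and Lemma~\ref{lemma:radical} applies.

\smallskip
\emph{Types $\mathsf F_4$, $\mathsf E_6$, ${}^2\mathsf E_6$, $\mathsf E_7$, $\mathsf E_8$.} Choose the following sets of nodes, so that $E_I=SL_n(q)$. The last column is the system of roots orthogonal to $I$. Each of its components contains exactly one node of $J'$.
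\[
\begin{array}{l|l|c|l|l|l}
 & I & n & J & J' & I^\perp\\\hline
\mathsf F_4 & 1,2 & 3 & 3,4 & 4 & \mathsf A_2\\
\mathsf E_6,\ {}^2\mathsf E_6 & 2,4 & 3 & 1,3,5,6 & 1,6 & 2\mathsf A_2\\
\mathsf E_7 & 1,3,4,5,6,7 & 7 & \varnothing & \varnothing & \varnothing\\
\mathsf E_8 & 2,4,5,6,7,8 & 7 & 1,3 & 1 & \mathsf A_1
\end{array}
\]
Let $x\in E_I$ be irreducible with an eigenvalue $\xi$ of order $m=(q^n-1)/(q-1)$. Let $y\in E_{J'}$ be given in every factor by one matrix $y_0\in SL_2(q)$ with eigenvalues $\eta^{\pm1}$ of order $q+1$. (For ${}^2\mathsf E_6$ the only factor is $SL_2(q^2)$.) Put $l=xy$.

Let us check that $\beta(l)\neq1$ for every root $\beta$. If $\beta$ lies in the span of $I$, then $\beta(l)=\beta(x)\neq1$. If $\beta\in I^\perp$, then $\beta(l)\in\{\eta^{\pm1},\eta^{\pm2}\}$. Any other $\beta$ restricts to a minuscule weight of $SL_n$, because $I$ consists of long roots. So $\beta(x)=\xi^s$, where $s$ is the sum of a proper non-empty subset of $\{1,q,\ldots,q^{n-1}\}$. Then $\xi^{sq}=\xi^{s'}$, where $s'\neq s$ is the sum of the cyclically shifted subset. Since $0<s,s'<m$, the value $\beta(x)$ is not in $\F_q=\F_{q^n}\cap\F_{q^2}$. But $\beta(y)\in\F_{q^2}$, so $\beta(l)\neq1$.

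Thus $l$ is regular. It is real because either $-1\in W$, or $l$ lies in the subgroup of type $\mathsf F_4$ fixed by the graph automorphism of $\mathsf E_6$. As $y_0$ is real, $x^{-1}y$ is conjugate to $l^{-1}$, and so it belongs to $C$ too.

Apply Lemma~\ref{lemma:levi} with $f=\chi_{y_0}$. There is $Y\in E_{J'}$ such that all components of $Y$ and $AY$ have characteristic polynomial $f$. By Lemma~\ref{lemma:prime} there is $X\in E_I$ with $\chi_X=\chi_x$ and $\chi_{BX}\in\{\chi_x,\chi_x^*\}$. Lemma~\ref{lemma:radical} applies to $l_1=BX\cdot AY$ and $l_2=XY$.

\smallskip
\emph{Types $\mathsf G_2$, ${}^3\mathsf D_4$, ${}^2\mathsf F_4$ with $q>2$.} For $\mathsf G_2$ and ${}^3\mathsf D_4$ let $J$ be the set of nodes orthogonal to the highest root. For ${}^2\mathsf F_4$ let $J=\{1,4\}$. Then $E_J=SL_2(K)$, where $K=\F_{q^3}$ for ${}^3\mathsf D_4$ and $K=\F_q$ otherwise. By \eqref{eq:gauss} we may assume $g\in Q_J^-BQ_J^+$, with $B\in SL_2(K)$ non-scalar or the identity.

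Let $q$ be even. There is a semisimple $z$ with $C_G(z)=L_J$. For $\mathsf G_2$ and ${}^3\mathsf D_4$ evaluate the coroot of the highest root at any $a\in\F_q\setminus\{0,1\}$; for ${}^2\mathsf F_4$ see \cite{Shi}. Take $l=zu$, with $u\in SL_2(K)$ an involution. This element is real, since $z$ is real and all involutions of $SL_2(K)$ are conjugate. As $|K|\geqslant4$ is even, $B$ is a product $u_1u_2$ of two involutions. Use Lemma~\ref{lemma:radical} with $l_i=zu_i$.

Let $q$ be odd. Then $L_J=\{A\in GL_2(K)\mid\det A\in\F_q\}$. With $V$ the natural module, it acts on the two layers of $Q_J^+$ by $\det$ and by
\[ S^3V\otimes{\det}^{-1}\ \text{ for }\mathsf G_2,\qquad V\otimes V^{(q)}\otimes V^{(q^2)}\otimes{\det}^{-1}\ \text{ for }{}^3\mathsf D_4. \]
Let $l\in L_J$ have eigenvalues $\lambda$ and $-\lambda^{-1}$, with $\lambda$ of order $2(|K|+1)$. The value of a root at $l$ is either $-1$ or $\pm\lambda^j$ with $0<|j|\leqslant|K|$. So $l$ is regular, and it is real because $-1\in W$. The polynomial $f=\chi_l$ is irreducible, $f^*\neq f$, and $f(0)=f^*(0)=-1$. Apply Lemma~\ref{lemma:prime} with $h=f^*$, and then Lemma~\ref{lemma:radical}.

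\smallskip
\emph{The groups ${}^3\mathsf D_4(2)$ and ${}^2\mathsf F_4(2)'$.} An element $x$ of order $13$ is real. It suffices to show that for $g\neq1$ the sum
\[ \Sigma(g)=\sum_{\psi\neq1}\psi(x)^2\psi(g)/\psi(1) \]
has absolute value less than $1$. By the Cauchy--Schwarz inequality, a set $\Psi$ of characters contributes at most $\kappa(\Psi)\,|C_S(g)|^{1/2}$, where $\kappa(\Psi)^2=\sum_{\psi\in\Psi}\psi(x)^4/\psi(1)^2$. The data below are from \cite{Atlas}.

In ${}^3\mathsf D_4(2)$ the non-trivial characters not vanishing at $x$ have degrees $196$, $324$, $4096$, with $\psi(x)=\pm1$, and $3969$ (three characters, with $\sum\psi(x)^2=9$). For them $\kappa<0.007$. This is enough outside the class $2A$, since there $|C_S(g)|\leqslant3584$. On $2A$ their values are $-28,36,0,-63$, so $\Sigma(g)=-\frac17+\frac19-\frac17$.

In ${}^2\mathsf F_4(2)'$ the degrees are $27$, $27$, $300$, $675$, $1728$, with $\psi(x)=\pm1$, and $2048$ (two characters, with $\sum\psi(x)^4=31$). For them $\kappa<0.053$. This is enough if $g^2\neq1$, since then $|C_S(g)|\leqslant192$. On involutions the characters of degree $27$ take the values $-5$ and $3$, the others have $\kappa<0.005$, and $|C_S(g)|\leqslant10240$. Hence $|\Sigma(g)|<\frac{10}{27}+0.51<1$.
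\end{proof}

\section{Final remarks}
If $C^2=S$, then $C=C^{-1}$, and every element of $S$ is a commutator. So Theorem~\ref{thm:main} gives another proof of Ore's conjecture. For groups of Lie type it avoids the induction and the computer calculations of \cite{LOST}.

The restrictions in Section~2 cannot simply be dropped. A transvection $1+w\varphi$ never links an irreducible $f$ to itself, because this would force $\varphi X^iw=0$ for all $i$. This is why Lemma~\ref{lemma:corner} needs an extra dimension and Lemma~\ref{lemma:prime} a second polynomial. The character table of $GL_3(2)$ shows one more exception: an element of order $4$ does not link $t^3+t+1$ to $t^3+t^2+1$. It would be interesting to list all primary matrices for which the conclusion of Lemma~\ref{lemma:nonprimary} fails.

\end{document}
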